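# Private Shortest-Path Distances from Local Packing

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the differentially private release of shortest-path distances in a public graph with $n$ vertices, $m$ edges and private edge weights. We prove three results.

1. All distances can be released with additive error $\tilde O(m^{1/4})$. This matches the known lower bound, so it settles the error as a function of $m$ up to logarithmic factors.
2. All distances from one source can be released with polylogarithmic error under pure privacy.
3. In undirected graphs, stretch $1+\eta$ allows additive error $n^{o(1)}$. This answers a question of Ghazi, Kumar, Manurangsi and Nelson.

All three rest on a general theorem: for any family of low-sensitivity queries, linear or not, packing is the only obstruction to pure differential privacy, up to polylogarithmic factors. Our mechanisms are information-theoretic, and we do not claim polynomial running time.

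## 1. Introduction

### The problem

The model is due to Sealfon [Sea16]. A simple graph $G=(V,E)$ without isolated vertices is public, and its weights $w\in\mathbb R_{\ge0}^E$ are private. Weights $w,w'$ are *neighbors* if $\|w-w'\|_1\le1$. A mechanism $\mathcal M$ is $(\varepsilon,\delta)$-DP if
$$\Pr[\mathcal M(w)\in\mathcal E]\le e^\varepsilon\Pr[\mathcal M(w')\in\mathcal E]+\delta$$
for all neighbors and all events $\mathcal E$. It is $\varepsilon$-DP, or *pure*, if $\delta=0$.

We want to release the distances $d_w(u,u')$. Reachability is public, so we ignore unreachable pairs. A mechanism has *error* $\alpha$ if, on every input, all its answers are within $\alpha$ of the truth with probability at least $1-\beta$.

Throughout, $\varepsilon\in(0,1]$ and $\beta,\delta\in(0,\frac12]$. The notation $\tilde O$ hides powers of $\log(n/\beta)$ and, for approximate privacy, of $\log(1/\delta)$.

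### Previous results

Sealfon obtained error $\tilde O(n/\varepsilon)$ in general and polylogarithmic error on trees. The general bound was improved to $\tilde O(\sqrt n/\varepsilon)$ for approximate privacy [CGK+23, FLL22] and to $\tilde O(n^{2/3}/\varepsilon)$ for pure privacy [CGK+23]. Bodwin et al. [BDG+24] proved a lower bound of $\tilde\Omega(n^{1/4})$.

The best upper bounds I know for approximate privacy are in a December 2026 preprint [RED26]. It gives polynomial-time algorithms with error $n^{1/3+o(1)}/\varepsilon$ on general graphs and $n^{1/4+o(1)}/\varepsilon$ on planar graphs. My comparison with it is based on its abstract. An earlier preprint, arXiv:2407.06913, claimed exponent $1/4$ in general. To my knowledge it was withdrawn, and [RED26] lists $\tilde O(\sqrt n/\varepsilon)$ as the previous best bound.

With multiplicative stretch $k$, Ghazi et al. [GKMN22] obtained additive error $\tilde O(n^{1/2+O(1/k)}/\varepsilon)$ for pure privacy and $\tilde O(n^{1/3+O(1/k)}/\varepsilon)$ for approximate privacy. They asked whether multiplicative approximation allows additive error $n^{o(1)}$.

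### New results

Graphs may be directed or undirected, except in Theorem 4. No bound on the weights is assumed.

**Theorem 1.** For every graph and every public set of $P$ vertex pairs, there is an $(\varepsilon,\delta)$-DP mechanism that releases their distances with error $\tilde O(\min\{m,P\}^{1/4}/\varepsilon)$.

For sufficiently small constants $\varepsilon,\delta$, the optimal worst-case error for all-pairs distances on $m$-edge graphs is therefore $\tilde\Theta(m^{1/4})$ (see Section 5.4). In particular, error $\tilde O(n^{1/4}/\varepsilon)$ is achievable on every graph with $\tilde O(n)$ edges. The improvement over $n^{1/3+o(1)}$ is polynomial whenever $m\le n^{4/3-\Omega(1)}$.

**Theorem 2.** For every graph and every source, there is an $\varepsilon$-DP mechanism that releases all distances from the source with error $O(\log^8(n/\beta)/\varepsilon)$.

I know of no earlier subpolynomial bound for this problem on general graphs.

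**Corollary 3.** On every graph, all-pairs distances can be released with error $\tilde O(\sqrt n/\varepsilon)$ under $\varepsilon$-DP, and with error $\tilde O(n^{1/3}/\varepsilon)$ under $(\varepsilon,\delta)$-DP.

**Theorem 4.** For every undirected graph and every $\eta\in(0,1]$, there is an $\varepsilon$-DP mechanism whose output, with probability at least $1-\beta$, satisfies for all pairs
$$d_w\le\hat d\le(1+\eta)\,d_w+2^{O(\sqrt{\log n\,\log(2/\eta)})}\cdot\tilde O(1/\varepsilon).$$

To state the general theorem, let $(X,\rho)$ be a metric space of datasets, in which neighbors are points at distance at most 1. Let $F:X\to\mathbb R^P$ satisfy $\|F(v)-F(v')\|_\infty\le\rho(v,v')$. Define $N(w,T,\gamma)$ as the least number of parts in a partition of the ball $B(w,T)$ such that $F$ has $\ell_\infty$-diameter at most $\gamma$ on each part.

**Theorem 5.** Let $L=\lceil\log_2(4P/\beta)\rceil$ and $\gamma\ge1/\varepsilon$. Suppose that
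$$N(w,T,\gamma)\le2\exp\left(\frac{\varepsilon T}{1000L^4}\right)\qquad\text{for all }w\in X,\ T\ge1.\tag{1}$$
Then there is an $\varepsilon$-DP mechanism for $F$ with error $O(L^2\gamma+L^6/\varepsilon)$.

The standard packing argument [HT10] gives a converse. Assume that points at distance at most $T$ are joined by $\lceil T\rceil$ neighbor steps, and that some $\varepsilon'$-DP mechanism has error $\alpha$ with probability at least $1/2$. By group privacy, a subset of $F(B(w,T))$ with pairwise distances above $2\alpha$ has at most $2e^{\varepsilon'\lceil T\rceil}$ points. Hence $N(w,T,4\alpha)\le2e^{2\varepsilon'T}$ for $T\ge1$. So local packing characterizes pure privacy, up to polylogarithmic factors in the error and the privacy parameter, and an additive $O(L^6/\varepsilon)$.

### Related techniques

Some of our steps resemble the private facility location algorithm of Esencayi, Gaboardi, Li and Wang [EGLW19]. It marks heavy vertices of a tree and keeps only the *minimal* ones, whose costs can be charged to disjoint subtrees. It also scales its noise geometrically, so that one level dominates the total.

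We use minimal heavy vertices to compress a shortest-path tree (Section 4). We use a geometric schedule to turn that compression into a mechanism (Section 3). Section 5 parallels the super-set output viewpoint of [GLM+10, EGLW19]: we publish a list of hubs without publishing which pairs they serve well.

## 2. Standard tools

We use the following facts from [DR14].

- **Laplace mechanism.** Adding independent $\mathrm{Lap}(\Delta/\varepsilon)$ noise to a vector of $\ell_1$-sensitivity $\Delta$ is $\varepsilon$-DP.
- **Gaussian mechanism.** Let $\varepsilon<1$ and $\sigma=\Delta\sqrt{2\ln(2/\delta)}/\varepsilon$. If $\|g-g'\|_2\le\Delta$, then the Gaussians with means $g,g'$ and covariance $\sigma^2I$ satisfy the $(\varepsilon,\delta)$-DP inequality.
- **Exponential mechanism** [MT07]. Given scores $q_w(z)$ of sensitivity $\Delta$ on a finite set $Z$, choose $z$ with probability proportional to $e^{-\varepsilon q_w(z)/(2\Delta)}$. This is $\varepsilon$-DP. With probability at least $1-e^{-\xi}$, the chosen score exceeds the minimum by at most $(2\Delta/\varepsilon)(\ln|Z|+\xi)$.
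- **Composition.** Privacy parameters add under adaptive composition. Also, $K$ adaptive mechanisms, each $\varepsilon/(2\sqrt{2K\ln(2/\delta)})$-DP, are together $(\varepsilon,\delta)$-DP.

We write $\mathrm{sh}_t(r)=\operatorname{sign}(r)\max\{|r|-t,0\}$, applied coordinatewise to vectors. This map is 1-Lipschitz, vanishes exactly on $[-t,t]$, and satisfies $|r-\mathrm{sh}_t(r)|\le t$.

## 3. Local packing suffices: proof of Theorem 5

The mechanism answers random batches of queries of doubling size. It requires each new batch of answers to be consistent with all earlier batches on some dataset near the true one. These *witness* datasets drift away from the truth at a geometric rate. Condition (1) forces consecutive witnesses to nearly agree on almost all queries.

Each step is an inverse sensitivity mechanism [AD20], and the agreement argument is Occam's razor [BEHW87].

### 3.1 Discretization

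Let $w$ be the input. Note that $L\ge3$ and $P\le2^{L-3}$.

Release $a^0=F(w)+\mathrm{Lap}(2P/\varepsilon)^P$, which costs privacy $\varepsilon/2$. Put $R=2PL$. With probability at least $1-Pe^{-L}\ge1-\beta/4$, we have $\|a^0-F(w)\|_\infty\le R/\varepsilon\le R\gamma$.

Let $f_p(v)$ be the integer $\lfloor(F_p(v)-a^0_p)/\gamma\rfloor$, clipped to $[-R,R]$. On the event above,
$$\|a^0+\gamma f(w)-F(w)\|_\infty\le\gamma.$$
For all $v,v'$ we also have
$$\|f(v)-f(v')\|_\infty\le\big\lceil\|F(v)-F(v')\|_\infty/\gamma\big\rceil.\tag{2}$$

### 3.2 The mechanism

Set
$$\varepsilon_0=\frac{\varepsilon}{2L^2},\qquad k_j=10L^22^j,\qquad T_j=\frac{60L^3k_j}{\varepsilon},\qquad b=\lceil T_1/\gamma\rceil+4L.$$

The mechanism keeps a public state $(a,t,s)$, initially $(0,0,P)$, where $a$ is an integer vector in $[-R,R]^P$. The intended invariant is
$$\#\{p:|f_p(w)-a_p|>t\}\le s.\tag{3}$$
While $s\ge1$, it runs the following *phase*.

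1. Let $h(v)=\mathrm{sh}_t(f(v)-a)$. Let $C_0$ be the set of $v\in X$ for which $h(v)$ has at most $s$ nonzero entries. Let $J\ge1$ be least with $k_J\ge s$.
2. For $j=1,\dots,J$:
   - Form $S_j\subseteq[P]$ by including each query independently with probability $\min\{1,k_j/s\}$.
   - Let $Z_j$ be the set of restrictions $h(v)|_{S_j}$, for $v\in C_{j-1}$, that have at most $2k_j$ nonzero entries. Abort if $Z_j$ is empty.
   - For $z\in Z_j$, let $C(z)=\{v\in C_{j-1}:h(v)|_{S_j}=z\}$. Choose $z_j$ by the $\varepsilon_0$-DP exponential mechanism with score $\rho(w,C(z))$. Set $C_j=C(z_j)$.
3. Since $S_J=[P]$, the vector $z_J$ has all $P$ coordinates. Replace $(a,t,s)$ by $(a+z_J,\ t+b,\ s/2)$.

The final output is $a^0+\gamma a$.

For $v\in C_J$, each coordinate of $a+z_J$ lies between the corresponding coordinates of $a$ and $f(v)$. So $a$ stays in $[-R,R]^P$.

**Privacy.** There are at most $L$ phases, and $J\le L$ in each. The sets $Z_j$ and $C(z)$ are determined by earlier outputs and public randomness. Distance to a fixed nonempty set has sensitivity 1. The total privacy cost is at most $\varepsilon/2+L^2\varepsilon_0=\varepsilon$.

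### 3.3 Accuracy

Fix a phase at whose start (3) holds, so that $w\in C_0$. For the analysis, put $v_0=w$. After step $j$, choose a witness $v_j\in C_j$ with $\rho(w,v_j)\le\rho(w,C_j)+1$.

**The witnesses satisfy $\rho(w,v_j)\le T_j$.** This holds for $j=0$. Suppose it holds for $j-1$.

The witness $v_{j-1}\in C_0$ is fixed before $S_j$ is drawn. By a Chernoff bound, $h(v_{j-1})|_{S_j}$ has at most $2k_j$ nonzero entries, except with probability $e^{-k_j/3}$. In that case it belongs to $Z_j$, and the minimum score is at most $T_{j-1}$.

Entries of $h$ are integers in $[-2R,2R]$, so
$$|Z_j|\le(1+4RP)^{2k_j}\le e^{6Lk_j}.$$
Except with probability $e^{-Lk_j}$, the exponential mechanism therefore gives
$$\rho(w,v_j)\le T_{j-1}+\frac{28L^3k_j}{\varepsilon}+1\le T_j.$$

**Consecutive witnesses nearly agree.** Let $1\le j<J$. Fix a partition of $B(w,T_{j+1})$ as in (1), with one representative in each part. These do not depend on $S_j$. By (2), each coordinate of $h$ varies by at most 1 within a part.

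For representatives $y,y'$, let
$$D(y,y')=\{p:|h_p(y)-h_p(y')|>2\}.$$
The sample $S_j$ misses a fixed set of more than $s/(2L)$ queries with probability at most $e^{-k_j/(2L)}$. By (1), there are at most $4e^{0.24k_j/L}$ pairs of representatives. So, except with probability $4e^{-k_j/(4L)}\le4e^{-5L}$, every set $D(y,y')$ missed by $S_j$ has size at most $s/(2L)$.

Both $v_j$ and $v_{j+1}$ lie in $C_j\cap B(w,T_{j+1})$, so their $h$-values coincide on $S_j$. Their representatives $y,y'$ then differ by at most 2 on $S_j$, which means that $S_j$ misses $D(y,y')$. Hence
$$|h_p(v_j)-h_p(v_{j+1})|\le4$$
for all but $s/(2L)$ queries $p$.

**The invariant is preserved.** By (2), $\|h(w)-h(v_1)\|_\infty\le\lceil T_1/\gamma\rceil$. Sum the differences along $w,v_1,\dots,v_J$ and use $h(v_J)=z_J$. This gives $|h_p(w)-z_{J,p}|\le b$ for all but $s/2$ queries. Each query satisfying this bound has $|f_p(w)-a_p-z_{J,p}|\le t+b$. This is (3) for the new state.

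Each step fails with probability at most $6e^{-5L}$, and $6L^2e^{-5L}\le2^{-L}\le\beta/4$. At termination $s<1$, so (3) gives $\|f(w)-a\|_\infty\le Lb$. The error is at most
$$\gamma(1+Lb)=O(L^2\gamma+LT_1)=O(L^2\gamma+L^6/\varepsilon).\qquad\blacksquare$$

## 4. One source: proof of Theorem 2

Fix a source $o$. Let $X=\mathbb R^E_{\ge0}$ with the $\ell_1$ metric, and let $F(w)=(d_w(o,u))_u$, where $u$ ranges over the vertices reachable from $o$. Shortest paths can be taken simple, so $F$ is 1-Lipschitz.

**Proposition 6.** For all $w$ and all $T,\gamma>0$, we have $\ln N(w,T,\gamma)=O((T/\gamma)\log^2n)$.

Given the proposition, (1) holds for some $\gamma=O(\log^6(n/\beta)/\varepsilon)$, and Theorem 2 follows from Theorem 5.

To prove the proposition, fix $v\in B(w,T)$ and put $\theta=\gamma/4$. We give a short approximate description of $F(v)$ to a decoder who knows $w$, $T$ and $\theta$. No privacy is involved in this step.

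The first part of the description handles weight increases. It uses the doubling update of Winnow [Lit88].

**Lemma 7.** Let $M=2T\log_2(4m)$. From a list of at most $M/\theta$ vertex pairs, the decoder can compute $y\in X$ such that $\|y-v\|_1\le M$ and $d_y(p)\ge d_v(p)-\theta$ for every pair $p$.

*Proof.* The decoder maintains $y=w+z$, starting from $z_e=T/m$ for all $e$. On reading a pair $p$, it finds a simple $y$-shortest path $\pi$ for $p$, breaking ties by a fixed rule. It then doubles $z_e$ for every $e\in\pi$.

The encoder keeps appending a pair with $d_y(p)<d_v(p)-\theta$ as long as one exists. Let $c_e=\max\{v_e-w_e,0\}$, so $\|c\|_1\le T$. Just before each update,
$$w(\pi)+z(\pi)<v(\pi)-\theta\le w(\pi)+c(\pi)-\theta,$$
and so $z(\pi)+\theta<c(\pi)$.

Let $\Sigma$ be the sum of $c(\pi)$ over the updates so far. The last inequality shows that there have been at most $\Sigma/\theta$ updates, and that $\|z\|_1\le T+\Sigma$. Edge $e$ has been doubled exactly $\log_2(mz_e/T)$ times. Therefore
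$$\Sigma=\sum_ec_e\log_2\frac{mz_e}{T}\le T\log_2\big(m(1+\Sigma/T)\big)\le T\log_2(2m)+\frac\Sigma2,$$
where we used $\log_2(1+\xi)\le1+\xi/2$ for $\xi\ge0$.

Thus $\Sigma\le2T\log_2(2m)$ at all times. The process stops within $M/\theta$ updates, and $\|y-v\|_1\le2T+\Sigma\le M$. $\square$

*Proof of Proposition 6.* If $T\le\theta$, one part suffices. If $T\ge n\theta$, round every coordinate of $F(v)-F(w)$ toward zero to a multiple of $\theta$. This gives
$$\ln N\le n\ln(1+2T/\theta)=O((T/\theta)\log n).$$
So assume $\theta<T<n\theta$, and take $y$ from Lemma 7.

Fix a $v$-shortest-path tree rooted at $o$, and give each tree edge $e$ mass $|y_e-v_e|$. The total mass is at most $M$. Call a non-root vertex *heavy* if its current subtree, together with its parent edge, has mass above $\theta$.

Repeatedly choose a *minimal* heavy vertex, meaning one with no heavy proper descendant. Add it to a set $H$, and delete its subtree and parent edge. When no heavy vertex remains, add $o$ to $H$. The deleted pieces are disjoint, so $|H|\le1+M/\theta$.

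When a vertex joins $H$, none of its remaining children is heavy. Hence every tree vertex $u$ has an ancestor $x\in H$, possibly $u$ itself, such that the tree path from $x$ to $u$ has mass at most $\theta$.

For each $x\in H$, record a number $b_x\in d_w(o,x)+\theta\mathbb Z$ within $\theta$ of $d_v(o,x)$. There are $O(T/\theta)=O(n)$ possibilities for each. The decoder outputs
$$\phi(u)=\min_{x\in H}\{b_x+d_y(x,u)\}.$$

By Lemma 7, every term in the minimum is at least
$$d_v(o,x)+d_v(x,u)-2\theta\ge d_v(o,u)-2\theta.$$
The ancestor found above gives a term that is at most $d_v(o,u)+2\theta$. So $\|\phi-F(v)\|_\infty\le2\theta$.

Partition $B(w,T)$ by description. Then $F$ has diameter at most $4\theta=\gamma$ on each part. A description consists of $O(M/\theta)=O((T/\gamma)\log n)$ items, each with $n^{O(1)}$ possible values. $\blacksquare$

## 5. Error $m^{1/4}$: proof of Theorem 1

Each phase below halves the number $s$ of inaccurate answers. It first runs Theorem 2 from $k$ privately chosen hubs. After that, any one edge affects at most $s/k$ of the remaining corrections, so they can be released with little Gaussian noise.

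We certify this sensitivity bound by propose-test-release [DL09]. We then reduce the noise by least squares, as in the projection mechanism [NTZ13].

### 5.1 The mechanism

Let $Q$ be the set of $P$ pairs. For a sufficiently large constant $C$, set
$$L=\lceil\log_2(4n^2/\beta)\rceil,\qquad D=\min\{m,P\},\qquad k=\lceil\sqrt D\rceil,$$
$$\varepsilon_0=\frac{\varepsilon}{6L},\quad\delta_0=\frac{\delta}{2L},\quad\varepsilon_1=\frac{\varepsilon_0}{2\sqrt{6k\ln(2/\delta_0)}},\quad\alpha=\frac{CL^9\sqrt k\,\ln(L/\delta)}{\varepsilon}.$$
Each accuracy guarantee below is invoked with failure probability $\beta'=\beta/(10kL)$. Note that $\log(n/\beta')=O(L)$.

**A public net.** Release $\tilde w=w+\mathrm{Lap}(2/\varepsilon)^m$. Let $\mathcal N$ be the set of nonnegative points of the grid $(\varepsilon mP)^{-1}\mathbb Z^E$ within $\ell_\infty$-distance $(1+2\ln(m/\beta'))/\varepsilon$ of $\tilde w$. Abort if it is empty.

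Then $\ln|\mathcal N|=O(mL)$. With probability at least $1-\beta'$, the net contains a point $w^*$ with $\|w^*-w\|_1\le1/(\varepsilon P)$.

**State.** The public state $(a,t,s)$, with $a\in\mathbb R^Q$, starts at $(0,0,P)$. Call a pair $p$ *bad* if $|d_w(p)-a_p|>t$. The intended invariant is that at most $s$ pairs are bad.

Within a phase we also keep public *caps* $U_p$, reset to $+\infty$ at the start of the phase.

**Scores.** For weights $v$, a pair $p=(u,u')$ and a vertex $x$, put $d_v(p\mid x)=d_v(u,x)+d_v(x,u')$. Define the *margin*
$$\mu_v(p,x)=\max\big\{d_v(p\mid x)-d_v(p),\ \ d_v(p)-U_p,\ \ t+3\alpha-|d_v(p)-a_p|\big\}\in[0,\infty].$$

Let $\tau=\lfloor s/k\rfloor+1$. Let $q_v(x)$ be the smaller of $3\alpha$ and the $\tau$-th smallest of the margins $\mu_v(p,x)$, $p\in Q$. If $\tau>P$, put $q_v(x)=3\alpha$. Let $q_v^*=\min_xq_v(x)$.

Both $q_v(x)$ and $q_v^*$ are 3-Lipschitz in $v$. Neither decreases when caps are lowered.

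Finally, define the *correction vector* $g(v)\in\mathbb R^Q$ by
$$g_p(v)=\mathrm{sh}_{t+3\alpha}\big(\min\{d_v(p),U_p\}-a_p\big).$$

**Phases.** While $s\ge1$, do the following.

1. **Choose hubs.** Repeat $k$ times:
   - Choose $x\in V$ by the $\varepsilon_1$-DP exponential mechanism with score $q_w(x)$.
   - Run Theorem 2 from $x$, with privacy $\varepsilon_1$ each time, in $G$ and in the reversed graph. Adding the results gives estimates $\hat d(p\mid x)$, taken to be $\infty$ if there is no route through $x$.
   - For every $p$, set $U_p\leftarrow\min\{U_p,\ \hat d(p\mid x)-6\alpha\}$.
2. **Test.** Abort unless $q_w^*+\mathrm{Lap}(3/\varepsilon_0)>\alpha/2$.
3. **Measure.** Release $z=g(w)+\xi$, where $\xi$ is a centered Gaussian with covariance $\sigma^2I$ and $\sigma=\sqrt{s/k}\,\sqrt{2\ln(2/\delta_0)}/\varepsilon_0$.
4. **Denoise.** If $P\le m$, put $\hat g=z$. Otherwise let $\hat g$ be a point of $\{g(v):v\in\mathcal N\}$ closest to $z$ in $\ell_2$.
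5. **Update.** Replace $(a,t,s)$ by $(a+\hat g,\ t+11\alpha,\ s/2)$.

The final output is $a$. There are at most $L$ phases.

### 5.2 Privacy

**Lemma 8.** Fix any state and caps. If $q_w^*>3$, then $\|g(w)-g(w')\|_2\le\sqrt{s/k}$ for every neighbor $w'$ of $w$.

*Proof.* Move from $w$ to $w'$ one coordinate at a time. Every intermediate point $v$ is nonnegative and within distance 1 of $w$, so $q_v^*>0$. Hence, for each vertex $x$, at most $\tau-1\le s/k$ pairs have $\mu_v(p,x)=0$.

While the weight of an edge $e$ varies, each $g_p$ is continuous and piecewise linear, with slopes in $\{0,1\}$. Away from finitely many breakpoints, slope 1 requires all of the following:

- $e$ lies on a $v$-shortest path for $p$;
- $d_v(p)\le U_p$;
- $|d_v(p)-a_p|\ge t+3\alpha$.

Together these give $\mu_v(p,x)=0$, where $x$ is a fixed endpoint of $e$. So $\|\partial g/\partial v_e\|_2\le\sqrt{s/k}$. Integrating along the route, whose $\ell_1$-length is at most 1, proves the lemma. $\square$

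Step 1 consists of $3k$ mechanisms that are each $\varepsilon_1$-DP, so it is $(\varepsilon_0,\delta_0)$-DP.

Steps 2 and 3 together are $(2\varepsilon_0,\delta_0)$-DP. To see this, fix an ordered pair of neighbors $w,w'$ and note that the test is always $\varepsilon_0$-DP.

- If $q_w^*>3$, Lemma 8 shows that the Gaussian release satisfies the $(\varepsilon_0,\delta_0)$ inequality for this pair. Combining it with the test gives the claim.
- If $q_w^*\le3$, the test passes on $w$ with probability at most $\delta_0$, by the choice of $\alpha$. The probability of aborting on $w$ is at most $e^{\varepsilon_0}$ times that on $w'$. This again gives the claim.

Steps 4 and 5 are post-processing. The total cost is at most $(\varepsilon/2+3L\varepsilon_0,\ 2L\delta_0)=(\varepsilon,\delta)$.

### 5.3 Accuracy

Fix a phase that starts with at most $s$ bad pairs. For $C$ large enough, we may assume that each selected hub has score within $\alpha$ of the minimum. We may also assume that each call to Theorem 2 has error at most $\alpha/2$. Then, throughout the phase,
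$$U_p\ge d_w(p)-7\alpha.\tag{4}$$

**The test passes.** Call $p$ *served* once $U_p\le d_w(p)-3\alpha$. From then on, its margin is at least $3\alpha$ at every vertex.

Suppose a selected hub $x$ has $q_w(x)\le2\alpha$. Then at least $\tau$ pairs have margin at most $2\alpha$ at $x$. Each of them is not yet served, and is bad because $|d_w(p)-a_p|\ge t+\alpha$. Each becomes served in this round, since
$$\hat d(p\mid x)-6\alpha\le d_w(p)+2\alpha+\alpha-6\alpha=d_w(p)-3\alpha.$$

As $k\tau>s$, this cannot happen in all $k$ rounds. In some round, therefore, the selected score exceeds $2\alpha$, and so $q_w^*>\alpha$. Scores never decrease during the phase, so the test passes with probability at least $1-\beta'$.

**The correction is accurate.** We claim that, with probability at least $1-\beta'$,
$$\|\hat g-g(w)\|_2=O(\sigma\sqrt{DL}+1/\varepsilon).\tag{5}$$
If $P\le m$, this is a Gaussian tail bound.

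Otherwise put $g^*=g(w^*)$. Each $g_p$ is 1-Lipschitz, so $\|g^*-g(w)\|_2\le1/\varepsilon$. The net and the map $g$ are fixed before $\xi$ is drawn. A union bound over $v\in\mathcal N$ gives
$$\langle\xi,\ g(v)-g^*\rangle\le O(\sigma\sqrt{mL})\,\|g(v)-g^*\|_2.$$
Since $\|z-\hat g\|_2\le\|z-g^*\|_2$, we obtain
$$\|\hat g-g^*\|_2^2\le2\langle z-g^*,\ \hat g-g^*\rangle\le O(\sigma\sqrt{mL}+1/\varepsilon)\,\|\hat g-g^*\|_2.$$
This proves (5).

**The invariant is preserved.** Because $D/k\le k$ and $s\ge1$, the bound in (5) is at most $\alpha\sqrt{s/2}$ for large $C$. So $|\hat g_p-g_p(w)|\le\alpha$ for all but $s/2$ pairs.

By (4) and the definition of $g$, every pair satisfies $|d_w(p)-a_p-g_p(w)|\le t+10\alpha$. Hence at most $s/2$ pairs are bad after the update.

We invoked at most $1+L(3k+2)\le10kL$ accuracy guarantees, so all of them hold with probability at least $1-\beta$. At termination no pair is bad. The error is at most $11L\alpha=\tilde O(D^{1/4}/\varepsilon)$. $\blacksquare$

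### 5.4 Optimality in terms of $m$

The matching lower bound follows from two known results.

- Bodwin et al. [BDG+24] construct $n$-vertex planar weighted graphs with unique shortest paths whose path–edge incidence matrix $A$ has hereditary discrepancy $\tilde\Omega(n^{1/4})$.
- Muthukrishnan and Nikolov [MN12] show that, for sufficiently small constants $\varepsilon,\delta$, releasing $Ab$ for private $b\in\{0,1\}^m$ requires error $\Omega(\operatorname{herdisc}(A)/\log m)$.

Scale the weights of the planar graph so that adding any $b\in\{0,1\}^E$ changes no shortest path. The distance vector is then a public vector plus $Ab$. Since $m=O(n)$, error $\tilde\Omega(m^{1/4})$ is necessary.

### 5.5 Proof of Corollary 3

We use the hub reduction of [CGK+23]. Fix a shortest path for each pair, and an integer $h$. With probability at least $1-\beta/3$, a random set $S$ of $\tilde O(n/h)$ vertices meets both the first $h$ and the last $h$ vertices of every such path with more than $h$ edges.

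Release $\tilde w=w+\mathrm{Lap}(2/\varepsilon)^m$. Let $\tilde d^h(u,u')$ be the least $\tilde w$-weight of a walk from $u$ to $u'$ with at most $h$ edges. With probability at least $1-\beta/3$, these values are all within $\tilde O(h/\varepsilon)$ of the corresponding values for $w$.

With the remaining budget, release estimates $\hat d$ on $S\times S$ that have error $\alpha_S$ with probability at least $1-\beta/3$. Output
$$\min\Big\{\tilde d^h(u,u'),\ \min_{x,x'\in S}\big[\tilde d^h(u,x)+\hat d(x,x')+\tilde d^h(x',u')\big]\Big\}.$$

Every finite term is within $\alpha_S+\tilde O(h/\varepsilon)$ of the weight of an actual walk from $u$ to $u'$. For some term this walk is shortest: use the first term if the fixed path has at most $h$ edges, and otherwise use the path's first and last vertices in $S$. So the error is $\alpha_S+\tilde O(h/\varepsilon)$.

For pure privacy, run Theorem 2 from each vertex of $S$. This gives $\alpha_S=\tilde O(n/(h\varepsilon))$, and we take $h=\lceil\sqrt n\rceil$.

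For approximate privacy, Theorem 1 with $P\le|S|^2$ gives $\alpha_S=\tilde O(\sqrt{n/h}/\varepsilon)$, and we take $h=\lceil n^{1/3}\rceil$. $\blacksquare$

## 6. Stretch $1+\eta$: proof of Theorem 4

We recover Thorup–Zwick bunches [TZ05] from a small number of single-source releases. We then adapt the stretch analysis of [TZ06, HP19].

Connected components are public and can be handled separately, so assume $G$ is connected. Write $d=d_w$. Let $L=\lceil\log_2(4n/\beta)\rceil$ and $r=\lceil6/\eta\rceil$, and fix an integer $1\le k\le L$. Constants are chosen so that the high-probability events below hold together with probability at least $1-\beta$.

Theorem 2 also releases $d(\cdot,S)$ for any public nonempty set $S$: add a new source joined to $S$ by edges of weight zero.

### 6.1 A private graph

Let $A_0=V$ and $A_k=\emptyset$. For $0<i<k$, form $A_i$ by sampling vertices independently with probability $n^{-i/k}$. Put $R_i(u)=d(u,A_i)$, which is $\infty$ if $A_i$ is empty. Define the *bunch*
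$$B_i(u)=\{x\in A_i:d(u,x)<R_{i+1}(u)\}.$$

With high probability, only $O(Ln^{(i+1)/k})$ vertices are at distance less than $R_{i+1}(u)$ from $u$. Since $A_i$ is independent of $A_{i+1}$, a Chernoff bound then shows that all bunches have size at most some fixed integer $b=O(Ln^{1/k})$.

For each $i<k$, draw a family $\mathcal S_i$ of $\Theta(bL)$ subsets of $A_i$, each sampled at rate $1/(2b)$. Given $u\in V$ and $x\in A_i$, one such subset contains $x$ and no other member of $B_i(u)$ with probability at least $1/(4b)$. So with high probability, $\mathcal S_i$ contains such a subset for every $u$ and $x$.

Use Theorem 2 to release $\hat d(\cdot,S)$ for all nonempty sets in these families, and $\hat R_i$ for all nonempty $A_i$. Put $\hat R_i=\infty$ for empty $A_i$. Also release Laplace-perturbed weights $\tilde w$.

Split the budget $\varepsilon$ equally among these $O(kbL)$ releases. With high probability they all have error at most some public $\alpha=\tilde O(n^{1/k}/\varepsilon)$. Everything that follows is post-processing.

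For $u\in V$ and $x\in A_i$, let
$$\lambda_i(u,x)=\max\{\hat d(u,S):x\in S\in\mathcal S_i\}.$$
Every $S$ containing $x$ has $d(u,S)\le d(u,x)$. The isolating subset has $d(u,S)\ge\min\{d(u,x),R_{i+1}(u)\}$. Thus
$$\min\{d(u,x),R_{i+1}(u)\}-\alpha\le\lambda_i(u,x)\le d(u,x)+\alpha.\tag{6}$$

Build an undirected graph $H$ on $V$ as follows.

- Include every edge $e\in E$ with weight $\tilde w_e+\alpha$, which lies in $[w_e,w_e+2\alpha]$.
- Whenever $\lambda_i(u,x)<\hat R_{i+1}(u)-2\alpha$, add a *shortcut* $ux$ of weight $\lambda_i(u,x)+\alpha$.

The output is the distance function $d_H$.

If a shortcut is added, then $\lambda_i(u,x)+\alpha<R_{i+1}(u)$. By (6), its weight lies in $[d(u,x),d(u,x)+2\alpha]$. In particular $d_H\ge d$. Also by (6),
$$x\in A_i\ \text{ and }\ d(u,x)<R_{i+1}(u)-4\alpha\quad\Longrightarrow\quad\text{the shortcut }ux\text{ is added}.\tag{7}$$

### 6.2 Stretch

**Lemma 9.** Let $\ell_0\ge4\alpha$, $\ell_i=r^i\ell_0$ and $e_i=6\ell_i/r+(4r^i-2)\alpha$. For $0\le i<k$, if $d(u,u')\le\ell_i$ and $R_{i+1}(u)>3\ell_i$, then $d_H(u,u')\le d(u,u')+e_i$.

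*Proof.* We use induction on $i$. For $i=0$, (7) gives the shortcut $uu'$, whose error is at most $2\alpha\le e_0$.

Let $i\ge1$. Along a shortest path from $u$ to $u'$, alternately take a maximal segment of length at most $\ell_{i-1}$ and one connecting edge. A segment may be a single vertex. A segment together with its following edge has length above $\ell_{i-1}$. So there are at most $r-1$ connecting edges and at most $r$ segments.

Suppose every segment starts at a vertex where $R_i>3\ell_{i-1}$. By induction, the total error is at most $re_{i-1}+2(r-1)\alpha=e_i$.

Otherwise some $x\in A_i$ is within distance $3\ell_{i-1}$ of a vertex of the path. Then
$$d(u,x)+d(x,u')\le d(u,u')+6\ell_{i-1}.$$
Each of $d(u,x)$ and $d(u',x)$ is at most $\ell_i+3\ell_{i-1}\le2\ell_i-4\alpha$. Both $R_{i+1}(u)$ and $R_{i+1}(u')$ exceed $2\ell_i$. By (7), the shortcuts $ux$ and $u'x$ are both present. The error is at most $6\ell_{i-1}+4\alpha\le e_i$. $\square$

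For any pair $u,u'$, apply Lemma 9 with $i=k-1$ and $\ell_0=\max\{4\alpha,\ d(u,u')/r^{k-1}\}$. Its hypotheses hold because $R_k=\infty$. We obtain
$$d_H(u,u')\le(1+\eta)\,d(u,u')+8r^{k-1}\alpha.$$
Taking $k=\lceil\sqrt{\log n/\log r}\,\rceil$ gives $r^{k-1}n^{1/k}\le2^{2\sqrt{\log_2n\,\log_2r}}$, which proves the theorem. $\blacksquare$

## 7. What remains open

Theorem 1 determines the error in terms of $m$. It does not close the gap in terms of $n$ alone: on dense graphs, the optimal error under approximate privacy still lies between $\tilde\Omega(n^{1/4})$ and $\tilde O(n^{1/3})$.

The selection step in Theorem 5 and the least-squares step in Theorem 1 range over exponentially many candidates. Whether the same errors can be achieved in polynomial time is open.
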